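\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\ca}{\mathcal}
\newcommand{\up}{\uparrow}
\newcommand{\ta}{\tilde\angle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\bary}{\operatorname{bar}}

\begin{document}

\title[Polyhedral approximation in dimension two]
{Polyhedral approximation of two-dimensional metric spaces with curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C20, 20F67}
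\keywords{Upper curvature bound; polyhedral approximation; Lipschitz homotopy convergence}

\begin{abstract}
We approximate every complete, locally compact, two-dimensional length space of curvature $\le\kappa$ by simplicial complexes of curvature $\le\kappa$ whose faces have constant curvature $\kappa$. The approximating maps are homotopy equivalences with Lipschitz constants tending to one. This removes geodesic completeness from the approximation theorem of Nagano, Shioya and Yamaguchi, and proves a conjecture of Lytchak and Stadler.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\ca X_\kappa$ be the class of complete, locally compact length spaces that are locally $\CAT(\kappa)$ and have dimension at most two. Burago and Buyalo \cite{BB} characterized the polyhedral spaces in this class and raised the problem of approximating the others by them. For \emph{geodesically complete} $X\in\ca X_\kappa$, Nagano, Shioya and Yamaguchi proved the following.
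\begin{itemize}
\item Small balls of $X$ are finite unions of Lipschitz disks, possibly branched, at points where the space of directions is a connected graph \cite{NSY1}.
\item $X$ is a pointed limit of geodesically complete polyhedral locally $\CAT(\kappa)$-spaces, under Lipschitz homotopy equivalences with constants tending to one \cite[Theorem 1.1]{NSY2}. The approximating metrics can be taken piecewise smooth.
\end{itemize}

Without geodesic completeness there is no such local description. The product of an interval and a compact tree, for instance, can have infinite area and fail to be doubling. Lytchak and Stadler \cite{LS} showed that in dimension two the curvature bound passes to suitable subsets. They conjectured that every compact two-dimensional nonpositively curved space is homotopy equivalent to a finite nonpositively curved Euclidean $2$-complex \cite[Conjecture 2]{LS}.

In this paper we prove the approximation theorem for the whole class $\ca X_\kappa$, with faces of constant curvature. Let $M^2_\kappa$ be the model plane of curvature $\kappa$. An \emph{$M^2_\kappa$-complex} is a simplicial complex of dimension at most two, glued isometrically from geodesic simplices of $M^2_\kappa$.

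\begin{defn}
A $1$-Lipschitz map $f:P\to X$ is an \emph{$\e$-equivalence} if there are a $(1+\e)$-Lipschitz map $g:X\to P$ and homotopies from $g\circ f$ to $1_P$ and from $f\circ g$ to $1_X$, each satisfying
\[
|H(a,s),H(b,t)|\le(1+\e)|a,b|+\e|s-t|\qquad(0\le s,t\le1).
\]
\end{defn}

\begin{thm}\label{thm:main}
For every $X\in\ca X_\kappa$ and $\e>0$, there are a locally finite $M^2_\kappa$-complex $P\in\ca X_\kappa$ and an $\e$-equivalence $f:P\to X$. If $X$ is compact, then $P$ is finite. If $X$ is geodesically complete, then so is $P$.
\end{thm}

An $\e$-equivalence has $\e$-dense image and satisfies
\[
|f(a),f(b)|\le|a,b|\le(1+\e)|f(a),f(b)|+2\e .
\]
For $\e\le1$, reparametrizing the homotopies makes it a $(1+2\sqrt\e,\sqrt\e)$-Lipschitz homotopy equivalence in the terminology of \cite{NSY2}. Thus Theorem \ref{thm:main} contains \cite[Theorem 1.1]{NSY2} and improves it in three respects: geodesic completeness is not assumed, the faces are geodesic triangles of constant curvature, and $f$ is $1$-Lipschitz.

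The case $\kappa=0$ gives the conjecture of Lytchak and Stadler.

\begin{cor}\label{cor:LS}
Every compact two-dimensional space of nonpositive curvature is homotopy equivalent to a finite Euclidean simplicial complex of nonpositive curvature and dimension at most two.
\end{cor}

\begin{rem}
(1) If $\kappa\le0$ and $X$ is $\CAT(\kappa)$, then $P$ is simply connected and hence $\CAT(\kappa)$.

(2) By Corollary \ref{cor:LS}, the fundamental group of a compact connected two-dimensional nonpositively curved space acts freely and cocompactly on a $\CAT(0)$ triangle complex. So the Tits alternative of Osajda and Przytycki \cite{OP} applies to it.

(3) We do not extend the Gauss--Bonnet theorem of \cite{NSY2}.
\end{rem}

The proof does not use the results of \cite{BB,NSY1,NSY2}, but it borrows several ideas. Replacing cone-like pieces by comparison cones is the surgery of \cite{NSY1,NSY2}; we apply it to all cells of a weighted Voronoi decomposition at once. Supports of cycles are used as in \cite{BKS,Ri,LS}, and the local angle estimates are those of \cite{LN,NSY1}. Smoothing by averages and barycenters has precedents in \cite{GK,LeN}.

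The paper is arranged as follows. Section \ref{sec:prelim} collects the tools. In Section \ref{sec:smooth}, we turn rough approximations into $\e$-equivalences by averaging over random geodesic contractions. In Section \ref{sec:core}, we replace $X$ by a subspace that is geodesically complete outside a locally finite union of segments. In Section \ref{sec:poly}, we approximate such spaces by $M^2_\kappa$-complexes and finish the proof.

\section{Preliminaries}\label{sec:prelim}

After rescaling, we assume $|\kappa|\le1$. We write $B(x,r)$ for the closed ball, $d_x$ for the distance from $x$, $\Sigma_x$ for the space of directions, and $\up_x^y$ for the direction of the geodesic $[x,y]$. Comparison angles $\ta$ are taken in $M^2_\kappa$. A closed ball is \emph{small} if it has radius at most $1/20$ and is convex and $\CAT(\kappa)$. The constants in $O(\cdot)$ are absolute.

Spaces in $\ca X_\kappa$ are proper. A \emph{scale} on a proper space is a positive $10^{-3}$-Lipschitz function. Every function that is locally bounded below by positive constants dominates a scale. For compact spaces, all scales below may be taken constant. We often use that a bound for the pointwise Lipschitz constant at all points of a length space is a global Lipschitz bound.

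\subsection{Comparison estimates}

General references are \cite{AKP,BH}. In a $\CAT(\kappa)$-space of diameter at most $1$, the function $d_q$ is convex, and its derivative at $x\ne q$ in a direction $v$ is $-\cos\angle(v,\up_x^q)$. Let $\Phi^q_t$ move each point a distance $t$ towards $q$, stopping at $q$. This map is $1$-Lipschitz. By Alexandrov's lemma,
\begin{equation}\label{eq:alex}
\angle axy+\angle yxb\le\ta axb\qquad(y\in[a,b],\ x\notin[a,b]).
\end{equation}

If $X\in\ca X_\kappa$, then $\Sigma_x$ is a $\CAT(1)$-space of dimension at most one \cite{Kl}, so its triangles of perimeter $<2\pi$ are tripods. For such a triangle, the sides $[\xi,v]$ and $[\xi,v']$ share an initial segment of length
\begin{equation}\label{eq:tripod}
\tfrac12\bigl(\angle(\xi,v)+\angle(\xi,v')-\angle(v,v')\bigr).
\end{equation}

\begin{lem}[cf.\ {\cite[Section 7]{LN}}]\label{lem:angle}
Let $B(x,3s)$ be a compact small ball and $\eta>0$. There is $\rho\in(0,s)$ such that
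\[
\ta xyw+\angle wyq\le\pi+\eta
\]
whenever $0<|x,y|<\rho$, $y\in[x,q]$ and $|y,q|=|y,w|=s$.
\end{lem}
\begin{proof}
Let $y_n\to x$, $q_n\to q$ and $w_n\to w$ be such configurations. By upper semicontinuity, $\limsup\angle w_ny_nq_n\le\angle wxq$. Also
\[
\ta xy_nw_n\le\pi-\ta y_nxw_n+o(1)\le\pi-\angle q_nxw_n+o(1),
\]
and $\angle q_nxw_n\to\angle qxw$. Add the two estimates.
\end{proof}

\begin{lem}\label{lem:polygon}
Let $B$ be a small ball and $x\in B$. If a closed geodesic polygon $a_1\cdots a_na_1$ in $B\setminus\{x\}$ is not null-homotopic there, then $\sum_i\ta a_ixa_{i+1}\ge2\pi$.
\end{lem}
\begin{proof}
Otherwise \eqref{eq:alex} gives $\angle a_1xy<\pi$ for every point $y$ of the polygon. The geodesics $[a_1,y]$ then contract it in $B\setminus\{x\}$.
\end{proof}

\begin{lem}\label{lem:radius}
Let $Z$ be a complete locally $\CAT(\kappa)$ length space, $z\in Z$ and $R\le1$. Suppose that every loop at $z$ of length $<R$ contracts through loops at $z$ of length $<\pi/2$. Then $B(z,R/5)$ is convex and $\CAT(\kappa)$.
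\end{lem}
\begin{proof}
The lifting globalization theorem \cite[Chapter 9]{AKP} gives a $\CAT(\kappa)$-space $\hat Z$ and a locally distance-preserving map $(\hat Z,\hat z)\to(Z,z)$ such that every path from $z$ of length $<\pi/2$ lifts uniquely from $\hat z$. Lifting the contractions shows that loops at $z$ of length $<R$ lift to loops. Hence the map is a length-preserving bijection between the open balls of radius $R/2$, and an isometry between the balls of radius $R/5$.
\end{proof}

\subsection{Interiors of Jordan curves}

Let $B$ be a small ball in $X\in\ca X_\kappa$ and $J\subset B$ a Jordan curve. Its \emph{interior} $\inte J$ is the set of $y\in B\setminus J$ such that $J$ is not null-homologous in $B\setminus\{y\}$.

\begin{thm}[\cite{LS}]\label{thm:LS}\leavevmode
\begin{enumerate}
\item $\inte J$ is nonempty, and its closure is $J\cup\inte J$.
\item For $y\in\inte J$ and $x\in B\setminus\{y\}$, the geodesic $[x,y]$ can be prolonged beyond $y$ inside $\inte J$ until it reaches $J$.
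\item Let $A\subset B$ be closed and contain the interior of every Jordan curve in $A$. Then the set of points joined to a given point of $A$ by rectifiable curves in $A$ is $\CAT(\kappa)$ in its length metric.
\end{enumerate}
\end{thm}

Parts (1) and (2) are Lemma 13 and Proposition 14 of \cite{LS}. By (2), $\inte J$ lies in the open ball. Part (3) is proved in Section 5 of \cite{LS}, in the proofs of Theorem 1 and Corollary 2. Those results are stated under topological hypotheses on $A$, which are used there only to see that $A$ contains these interiors.

\subsection{Barycenters and Lipschitz extensions}

For probability measures, let $W_1(\mu,\nu)$ and $\|\mu-\nu\|$ be the suprema of $\int u\,d(\mu-\nu)$ over $1$-Lipschitz functions $u$ and over Borel functions with $|u|\le1$, respectively. The second supremum is unchanged if $u$ is also required to be Lipschitz.

\begin{lem}\label{lem:bar}
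A probability measure $\mu$ on a compact small ball of radius $r$ has a barycenter $\bary\mu$ in that ball, independent of the choice of the ball, such that $\bary\delta_z=z$ and
\[
|\bary\mu,\bary\nu|\le(1+O(r))\,W_1(\mu,\nu).
\]
\end{lem}
\begin{proof}
View the ball as the unit sphere of its Euclidean cone, which is $\CAT(0)$. There the barycenter is $1$-Lipschitz for $W_1$ and lies in every closed convex set containing the support \cite{St}. In particular it has distance at least $1-r$ from the vertex. Project it radially to the ball.
\end{proof}

\begin{thm}[{\cite[Lemma 2.3, Theorem 1.6]{LSc}}]\label{thm:ext}
Let $A$ be a nonempty closed doubling subset of a metric space $M$, and let $Z$ be a complete $\CAT(\kappa)$-space of diameter at most $1$. Every $L$-Lipschitz map $A\to Z$ has a $\Lambda L$-Lipschitz extension to $M$, where $\Lambda$ depends only on the doubling constant of $A$.
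\end{thm}

The Lipschitz connectedness of $Z$ required in \cite{LSc} holds with uniform constants, by geodesic coning.

\section{Smoothing of rough approximations}\label{sec:smooth}

The aim of this section is the following criterion.

\begin{thm}\label{thm:upgrade}
Given $X\in\ca X_\kappa$, $\e>0$ and a scale $R$ on $X$, there is a scale $\delta$ with the following property. Let $P$ be a proper length space, $f:P\to X$ a $1$-Lipschitz map and $\varphi:X\to P$ a Borel map. Suppose that for all $x,x'\in X$ and $z\in P$:
\begin{enumerate}
\item $B(\varphi(x),R(x))$ is small;
\item $|\varphi(x),\varphi(x')|\le|x,x'|+\delta(x)$ if $|x,x'|\le1$;
\item $|f\varphi(x),x|\le\delta(x)$ and $|\varphi f(z),z|\le\delta(f(z))$.
\end{enumerate}
Then $f$ is an $\e$-equivalence.
\end{thm}

\subsection{Random contractions}

The next result is a substitute for convolution.

\begin{prop}\label{prop:kernel}
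Let $B$ be a small ball in $X\in\ca X_\kappa$ and $0<\e<1/20$. There are $L<\infty$ and probability measures $\mu_x$ on $B\cap B(x,\e)$, for $x\in B$, such that
\[
W_1(\mu_x,\mu_y)\le|x,y|,\qquad\|\mu_x-\mu_y\|\le L|x,y|.
\]
\end{prop}
\begin{proof}
\emph{Step 1. Enlarging the ball.} Attach to a point of $B$ a segment of length $1/10$, with free end $p$. Let $F$ be a finite $\e/4$-dense subset of $B$. For each $z\in F$, take a closed disk $D_z\subset M^2_\kappa$ of diameter $1/2$. Glue an initial part of one of its diameters to $[p,z]$, and denote that diameter by $[p,q_z]$.

By Reshetnyak's gluing theorem, the result $B'$ is a compact $\CAT(\kappa)$-space of dimension at most two and diameter at most $1$. The circles $\pa D_z$ have distance at least $1/10$ from $B$. There is a $1$-Lipschitz retraction $B'\to B$: map $D_z$ to $[p,z]$ by $\min\{d_p,|p,z|\}$, and then collapse the added segment. So it suffices to construct the measures on $B'$.

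Let $N$ be the $\e$-neighborhood of $B$ in $B'$. Choose a finite set $Q\subset\bigcup_z\pa D_z$ containing $p$ and all $q_z$, such that consecutive points of $Q$ on each circle subtend an angle at most $1/10$ at every point of $N$. For $x\in N$, put
\[
\alpha(x):=\max_{z\in F}\,(-\cos\angle pxq_z).
\]
We claim that there is $\theta<1$ such that
\begin{equation}\label{eq:test}
\frac1{\sharp Q}\sum_{q\in Q}\sin\angle(v,\up_x^q)\le\theta
\qquad\text{if }\alpha(x)\ge-\tfrac12\text{ and }v\in\Sigma_x .
\end{equation}
Suppose that all the angles $\angle(v,\up_x^q)$ are within $1/10$ of $\pi/2$. Apply \eqref{eq:tripod} to consecutive points of $Q\cap\pa D_z$. It shows that all the geodesics $[v,\up_x^q]$ with $q\in Q\cap\pa D_z$ share an initial segment of length $\pi/2-3/20$. Hence $\angle pxq_z\le1/2$ for every $z$, whereas $\alpha(x)\ge-1/2$ gives $\angle pxq_z\ge\pi/3$ for some $z$. Thus $\theta=1-(1-\cos\frac1{10})/\sharp Q$ works.

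\emph{Step 2. The random sequence.} Set $R_i:=\e/(8i^2)$ and $T_i:=R_i/(8i^2)$. Choose $a_i\in Q$ and $t_i\in[0,T_i]$ uniformly and independently. For $x\in B$, define
\[
x_0:=\Phi^p_{\e/2}(x),\qquad x_i:=\Phi^p_{R_i}\Phi^{a_i}_{t_i}(x_{i-1}).
\]
The total displacement is less than $\e$. Let $\mu_x$ be the law of $\lim x_i$. All the maps used are $1$-Lipschitz, so $W_1(\mu_x,\mu_y)\le|x,y|$.

Let $N_i\subset N$ be the set of all possible values of $x_i$, over all $x\in B$. We show that
\begin{equation}\label{eq:good}
\alpha\ge-\tfrac12\quad\text{on every }N_i .
\end{equation}
Note that $-\cos\angle pyq_z$ is the right derivative at $0$ of the convex function $t\mapsto|\Phi^p_t(y),q_z|$.

Take $z\in F$ with $|x,z|\le\e/4$. Then $|x_0,z|\ge|x,z|$. Geodesics from $x$ and $x_0$ to $q_z$ pass through $z$, so $|x_0,q_z|\ge|x,q_z|$. Convexity gives $\alpha(x_0)\ge0$.

Next let $\alpha(x_{i-1})=-a$, attained at $z$, and put $y:=\Phi^{a_i}_{t_i}(x_{i-1})$. By convexity,
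\[
|\Phi^p_{R_i}(x_{i-1}),q_z|-|x_{i-1},q_z|\ge-aR_i .
\]
Since $|y,x_{i-1}|\le T_i$, it follows that $|x_i,q_z|-|y,q_z|\ge-aR_i-2T_i$. By convexity again, $\alpha(x_i)\ge-a-2T_i/R_i$. As $\sum2T_i/R_i<1/2$, we obtain \eqref{eq:good}.

\emph{Step 3. Regularization.} For a Lipschitz function $u$ on $B'$, set
\[
A_iu(y):=\frac1{\sharp Q}\sum_{q\in Q}\frac1{T_i}\int_0^{T_i}u\bigl(\Phi^p_{R_i}\Phi^q_t(y)\bigr)\,dt .
\]
Let $\ell_i(u)$ be the least constant such that $|u(\sigma(1))-u(\sigma(0))|\le\ell_i(u)\,\mathrm{length}(\sigma)$ for all Lipschitz curves $\sigma:[0,1]\to N_i$. We claim that
\begin{equation}\label{eq:recursion}
\ell_{i-1}(A_iu)\le\theta\,\ell_i(u)+2\|u\|_\infty/T_i .
\end{equation}
It suffices to consider a curve $\sigma$ in $N_{i-1}$ of length $l<T_i$. At almost every time, $\sigma$ has a right derivative in the tangent cone, of norm $|\sigma'|$ \cite[Proposition 2.20]{DGPS}. If $\beta_q$ is its angle with the direction to $q$, then $(d_q\circ\sigma)'=-|\sigma'|\cos\beta_q$.

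Fix $q\in Q$, and let $[r_-,r_+]$ be the range of $d_q\circ\sigma$. Let $\mathrm{pr}_\rho$ be the radial projection onto $B(q,\rho)$. For $\rho\le r_-$, comparison shows that $\mathrm{pr}_\rho\circ\sigma$ has speed at most $|\sigma'|\sin\beta_q$.

In the integrals defining $A_iu(\sigma(0))$ and $A_iu(\sigma(1))$, substitute $\rho=d_q(\sigma(k))-t$ for $k=0,1$. Both domains of integration contain $I:=[r_+-T_i,r_-]$, and the rest of each has length at most $l$. For $\rho\in I$, the curve $\Phi^p_{R_i}\circ\mathrm{pr}_\rho\circ\sigma$ lies in $N_i$. So the two normalized integrals differ by at most
\[
\ell_i(u)\int_0^1|\sigma'|\sin\beta_q\,ds+2l\|u\|_\infty/T_i .
\]
Averaging over $q$ and using \eqref{eq:test} and \eqref{eq:good} gives \eqref{eq:recursion}.

The expectation of $u(x_n)$ is $(A_1\cdots A_nu)(x_0)$. Iterate \eqref{eq:recursion} and apply it to the curve $\Phi^p_{\e/2}([x,y])$ in $N_0$. This gives
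\[
|\mathbb Eu(x_n)-\mathbb Eu(y_n)|\le\Bigl(\theta^n\Lip u+2\|u\|_\infty\sum_{i\ge1}\theta^{i-1}/T_i\Bigr)|x,y| .
\]
The series converges because $1/T_i$ grows polynomially. Let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upgrade}}

Take $\e'\ll\e$ and a scale $r\le\min\{\e',R/10\}$ such that all balls $B(x,10r(x))$ are small. Choose a locally finite family of small balls $B_i$ covering $X$, and a Lipschitz partition of unity $\chi_i$ supported in their interiors. Let $\mu^i_x$ be given by Proposition \ref{prop:kernel} on $B_i$, with parameter $\e_i\le\min_{B_i}r$ so small that $\sum_i\e_i\Lip\chi_i\le\e'$.

Put $\nu_x:=\sum_i\chi_i(x)\mu^i_x$, which is supported in $B(x,r(x))$. For $y$ near $x$,
\[
\nu_y-\nu_x=\sum_i\chi_i(x)(\mu^i_y-\mu^i_x)+\sum_i(\chi_i(y)-\chi_i(x))(\mu^i_y-\delta_y).
\]
Hence, for a locally bounded function $L$ and all $y$ near $x$,
\begin{equation}\label{eq:nu}
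W_1(\nu_x,\nu_y)\le(1+\e')|x,y|,\qquad\|\nu_x-\nu_y\|\le L(x)|x,y| .
\end{equation}
Choose a scale $\delta\le r$ with $L(x)\delta(x')\le\e'$ whenever $|x,x'|\le1$.

Given $f$ and $\varphi$, the measure $\varphi_*\nu_x$ is supported in $B(\varphi(x),2r(x))$ by (2). Define
\[
g(x):=\bary(\varphi_*\nu_x).
\]
Let $w$ be a $1$-Lipschitz function on $P$. Put $u:=w\circ\varphi$, $U:=B(x,2r(x))$ and $u_0(a):=\inf_{b\in U}(u(b)+|a,b|)$. Then $u_0$ is $1$-Lipschitz, and (2) gives $0\le u-u_0\le\sup_U\delta$ on $U$. Apply the first estimate of \eqref{eq:nu} to $u_0$ and the second to $u-u_0$. For $y$ near $x$, we get
\[
W_1(\varphi_*\nu_x,\varphi_*\nu_y)\le(1+2\e')|x,y| .
\]
By Lemma \ref{lem:bar}, $g$ is $(1+O(\e'))$-Lipschitz.

By (3), $|fg(x),x|\le3r(x)$ and $|gf(z),z|\le3r(f(z))$. So we may define the homotopies
\[
\bary\bigl((1-t)\delta_{fg(x)}+t\delta_x\bigr),\qquad\bary\bigl((1-t)\delta_{gf(z)}+t\delta_z\bigr).
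\]
By Lemma \ref{lem:bar}, they are $(1+O(\e'))$-Lipschitz in space and $O(\e')$-Lipschitz in $t$. This proves the theorem.\qed

\section{Reduction to tame spaces}\label{sec:core}

\begin{defn}
A space $Y\in\ca X_\kappa$ is \emph{tame} if there is a locally finite union $\Gamma\subset Y$ of geodesic segments such that every geodesic ending at a point of $Y\setminus\Gamma$ can be prolonged.
\end{defn}

\begin{thm}\label{thm:core}
For every $X\in\ca X_\kappa$ and $\e>0$, there is a closed subset $Y\subset X$ that is tame in its length metric, and whose inclusion is an $\e$-equivalence.
\end{thm}

\subsection{The core}

Let $\Gamma\subset X$ be a nonempty locally finite union of geodesic segments. Call a closed set $A\supset\Gamma$ \emph{extendable} if every $X$-geodesic ending at a point of $A\setminus\Gamma$ can be prolonged by a nontrivial segment contained in $A$. Since $A$ is closed, the prolongation can then be continued in $A$ as long as it does not meet $\Gamma$. By compactness, the closure of a union of extendable sets is extendable. So there is a largest extendable set $Y$, which we call the \emph{core} of $(X,\Gamma)$.

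If $J\subset Y$ is a Jordan curve in a small ball, then $Y\cup\inte J$ is extendable by Theorem \ref{thm:LS}(1),(2). Therefore
\begin{equation}\label{eq:filled}
\inte J\subset Y .
\end{equation}

\begin{lem}\label{lem:walk}
Let $B(x,3s)$ be a small ball of $X$, let $\eta\le1/10$, and let $\rho$ be as in Lemma \ref{lem:angle}. Every $y\in Y$ with $|x,y|<\rho$ is the starting point of a curve in $Y\cap B(x,3s)$ that either
\begin{enumerate}
\item ends at $x$ and has length at most $|x,y|/(1-2\eta)$, or
\item ends on $\Gamma$ and has length at most $3s$.
\end{enumerate}
\end{lem}
\begin{proof}
Assume $y\notin\Gamma\cup\{x\}$. Prolong $[x,y]$ in $Y$ by length $s$, to a point $q$. Then prolong $[q,y]$ in $Y$ by length $s$, to a point $w$. If one of these prolongations meets $\Gamma$, follow it to $\Gamma$ and stop.

Otherwise $\ta xyw\le\eta$ by Lemma \ref{lem:angle}. Move along $[y,w]$ for the distance $|x,y|$. We reach $y_1\in Y$ with $|x,y_1|\le2\eta|x,y|$. Repeat from $y_1$, and sum the geometric series.
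\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}

Let $R_0$ be a scale such that all balls $B(x,R_0(x))$ are small. Let $\delta$ be given by Theorem \ref{thm:upgrade} for $R=R_0/5$. Take a scale $s\le R_0/100$ with $100s(x')\le\delta(x)$ whenever $|x,x'|\le2$.

For each $x$, let $\rho(x)$ be given by Lemma \ref{lem:angle} for $s(x)$ and $\eta=1/10$. Choose a locally finite set $F$ such that the open balls of radius $\rho(x)$ around the points $x\in F$ cover $X$. Join every two points of $F$ at distance at most $2$ by a minimal geodesic. Subdivide these geodesics into pieces shorter than $s$, and join each subdivision point to a nearest point of $F$. Let $\Gamma$ be the union of $F$ and all these segments, and let $Y$ be the core of $(X,\Gamma)$.

The set $\Gamma$ is connected. By Lemma \ref{lem:walk}, the length metric of $Y$ is finite and satisfies
\begin{equation}\label{eq:dense}
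|y,F|_Y\le6s(y)\qquad(y\in Y).
\end{equation}

\emph{Topology.} Fix $x\in Y$. Apply Lemma \ref{lem:walk} with a ball so small that it either misses $\Gamma$ or meets it in a union of geodesics from $x$. This shows that $|x,y|_Y\to0$ as $|x,y|\to0$. Letting $\eta\to0$, we also get
\begin{equation}\label{eq:ratio}
|x,y|_Y=(1+o(1))|x,y|\qquad(x\in Y\setminus\Gamma,\ y\to x).
\end{equation}
So the two metrics define the same topology on $Y$, and $Y$ is a proper length space of dimension at most two.

\emph{Curvature.} By \eqref{eq:filled}, Theorem \ref{thm:LS}(3) applies to $Y\cap B(y,R_0(y))$ for $y\in Y$. Hence the ball of radius $R_0(y)/4$ around $y$ in the length metric of $Y$ is small. In particular $Y\in\ca X_\kappa$.

\emph{Tameness.} Let $\gamma$ be a unit speed $Y$-geodesic with $\gamma(0)=y\notin\Gamma$. Prolong the $X$-geodesics $[\gamma(t),y]$ in $Y$ by a fixed small length $l$, to points $w_t$. Along a sequence $t\to0$, we have $w_t\to w$ with $[y,w]\subset Y$, and $\angle^X\gamma(t)yw\ge\pi-\angle^Xw_tyw\to\pi$. By comparison and \eqref{eq:ratio},
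\[
|\gamma(t),w|_Y\ge|\gamma(t),w|\ge l+(1-o(1))t .
\]
By the first variation formula in $Y$, the geodesics $\gamma$ and $[y,w]$ make the angle $\pi$. So $Y$ is tame.

Finally, let $f:Y\to X$ be the inclusion, and let $\varphi(x)$ be a Borel choice of a nearest point of $F$. The two metrics agree on pairs of points of $F$ at distance at most $2$. Together with \eqref{eq:dense}, this gives conditions (2) and (3) of Theorem \ref{thm:upgrade}. Condition (1) follows from the curvature step. Thus $f$ is an $\e$-equivalence.\qed

\section{Approximation by polyhedral complexes}\label{sec:poly}

\begin{thm}\label{thm:tame}
The conclusions of Theorem \ref{thm:main} hold for every tame space $Y$.
\end{thm}

We assume that $Y$ is not a point. The set $\Gamma$ in the definition of tameness may be enlarged, and we fix it for now. Let $\eta\le1/100$ be an absolute constant, which will be decreased once, after Lemma \ref{lem:frontier}.

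\subsection{Local structure}

\begin{lem}\label{lem:local}
Each $x\in Y$ is the center of a small ball $B=B(x,r_x)$ with the following properties.
\begin{enumerate}
\item Every segment of $\Gamma$ that meets $B$ contains $x$ and has no endpoint in $B\setminus\{x\}$. Every geodesic from $x$ extends to length $r_x$.
\item $\angle xyz\ge\ta xyz-\eta$ for $y\in B\setminus\{x\}$ and $z\in B\setminus\{y\}$.
\item For $y\in B\setminus\{x\}$ and $v,v'\in\Sigma_y$,
\[
\angle(\up_y^x,v)+\angle(\up_y^x,v')+\angle(v,v')\le2\pi+\eta .
\]
\item $B$ is doubling and has finite two-dimensional Hausdorff measure.
\end{enumerate}
\end{lem}
\begin{proof}
Take a small ball $B(x,3l)$ in which the first assertion of (1) holds. A geodesic from $x$ can be prolonged until it meets $\Gamma$. If it meets $\Gamma\setminus\{x\}$ in this ball, then it is part of a segment of $\Gamma$ and continues along it. This proves (1).

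The set $\Gamma\cap B(x,3l)$ is a finite union of radii. To each of them, glue a disk of $M^2_\kappa$ of radius $6l$ along the initial half of a radius. We obtain a compact $\CAT(\kappa)$-space $\hat Y$ of dimension at most two, which contains $B(x,3l)$ as a convex subset.

The open ball of radius $3l$ around $x$ in $\hat Y$ is locally geodesically complete. To see this, it suffices to consider a geodesic that arrives from outside a disk $D$ at a point $y$ of the segment $I$ along which $D$ is glued. If $y$ is an endpoint of $I$, continue in $D$ along the prolongation of $I$. Otherwise let $a_\pm$ be the angles of the geodesic with the two directions of $I$, so that $a_++a_-\ge\pi$. Continue in $D$ in a direction making angles $\pi-a_+$ and $a_+$ with these two directions. Every curve from the geodesic to $D$ crosses $I$, so the resulting angle is $\pi$.

Locally compact, locally geodesically complete spaces with curvature bounded above are locally doubling. In dimension at most two, they have locally finite two-dimensional Hausdorff measure \cite[Sections 1 and 5]{LN}. This gives (4).

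Apply Lemma \ref{lem:angle} in $\hat Y$ with $l$ and $\eta/2$, and take $r_x<\min\{\rho,l/2\}$. Prolong $[x,y]$ and $[y,z]$ to points $q$ and $w$ at distance $l$ from $y$. Then
\[
\ta xyz\le\ta xyw\le\pi+\eta/2-\angle zyq\le\angle xyz+\eta/2,
\]
which proves (2). The same chain gives $\angle(\up_y^x,v)+\angle(v,\up_y^q)\le\pi+\eta/2$ for all $v\in\Sigma_y$. The triangle inequality through $\up_y^q$ now yields (3).
\end{proof}

Fix a scale $s_0$, depending only on $Y$, such that the balls $B(y,s_0(y))$ are small and have locally bounded doubling constants. Let $s\le s_0/100$ be a scale, tending to zero at infinity if $Y$ is not compact. The letter $\Lambda$ denotes locally bounded functions on $Y$ that do not depend on $\Gamma$ or $s$.

\subsection{Star-shaped cells}

For each $x$, choose $r(x)\in\{2^{-n}\}$ with $r(x)\le\min\{s(x),r_x/10\}$. We select centers as in the Besicovitch covering theorem. Let $x_j$ maximize $r$ among the points not contained in the open balls of radius $r(x_i)$ around $x_i$, $i<j$.

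The points $x_j$ with $r(x_j)\ge a>0$ are $a$-separated and lie in a compact set. So the process either stops or has $r(x_j)\to0$. In both cases the open balls cover $Y$, by maximality. A compact set is covered by finitely many of them and contains no later center. Hence the cover is locally finite.

Choose slightly smaller radii $r_j<r(x_j)$ such that the open balls still cover $Y$. Then
\begin{equation}\label{eq:sep}
|x_j,x_k|>\max\{r_j,r_k\}\qquad(j\ne k).
\end{equation}
Set $B_j:=B(x_j,r_j)$ and $u_j:=d_{x_j}-r_j$. By Lemma \ref{lem:local}(4) and Eilenberg's inequality \cite[2.10.25]{Fe}, almost every choice of the radii has the following property, which we assume:
\begin{equation}\label{eq:generic}
\begin{aligned}
&\ca H^1\bigl(B_j\cap\{u_j=u_k\}\bigr)<\infty&&(j\ne k),\\
&B_j\cap\{u_j=u_k=u_l\}\text{ is finite}&&(j,k,l\text{ distinct}).
\end{aligned}
\end{equation}

Define
\[
h_j:=\max\Bigl\{u_j,\ \max_{k\ne j}(u_j-u_k)\Bigr\},\qquad C_j:=\{h_j\le0\},\qquad G_j:=\{h_j=0\}.
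\]
Since $\min_ku_k<0$, the \emph{cell} $C_j$ is the set where $u_j=\min_ku_k$. It lies in the open ball of radius $r_j$ around $x_j$. The set $G_j$ consists of the points of $C_j$ that belong to another cell. The function $h_j$ is $2$-Lipschitz, and $h_j(x_j)=-r_j$ by \eqref{eq:sep}. Hence
\begin{equation}\label{eq:round}
r_j/2\le d_{x_j}<r_j\quad\text{on }G_j .
\end{equation}

\begin{lem}\label{lem:slope}
Let a geodesic start at $y\in B_j\setminus\{x_j\}$ in a direction $v$, and put $\beta:=\angle(v,\up_y^{x_j})$. The initial derivative of $h_j$ along it is at most $-1/3$ if $\beta\le1/10$, and at least $1/3$ if $\beta\ge\pi-1/10$.
\end{lem}
\begin{proof}
The derivative of $u_j$ is $-\cos\beta$, which satisfies these bounds. Suppose that $h_j(y)=u_j(y)-u_k(y)$. Then $y\in B_k$. By \eqref{eq:sep}, the side $[x_j,x_k]$ is the longest in the triangle $x_jyx_k$, so $\ta x_jyx_k\ge\pi/3-1/100$. Apply Lemma \ref{lem:local}(2) at whichever of $x_j,x_k$ has the larger value of $r$. It gives $\angle x_jyx_k\ge1$.

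The derivative of $u_j-u_k$ is $-\cos\beta+\cos\angle(v,\up_y^{x_k})$. If $\beta\le1/10$, then $\angle(v,\up_y^{x_k})\ge0.9$. If $\beta\ge\pi-1/10$, then $\angle(v,\up_y^{x_k})\le\pi-0.89$ by Lemma \ref{lem:local}(3). Both bounds follow from $\cos0.1-\cos0.89>1/3$.
\end{proof}

In particular, $h_j$ increases at a rate at least $1/3$ along geodesics from $x_j$ in $B_j$. Therefore
\begin{equation}\label{eq:star}
[x_j,w]\subset C_j\quad\text{and}\quad[x_j,w]\cap G_j=\{w\}\qquad(w\in G_j).
\end{equation}

\begin{lem}\label{lem:frontier}
Let $c:=10^{-5}$, $w\in G_j$ and $U:=B_j\cap B(w,cr_j)$.
\begin{enumerate}
\item There is a $7$-Lipschitz map $\Pi:U\to G_j$ that fixes $G_j\cap U$.
\item For $w'\in G_j\cap U\setminus\{w\}$, the angles $\ta x_jww'$ and $\ta x_jw'w$ lie in $[c_1,\pi-c_1]$. Here $c_1>0$ is an absolute constant, independent of $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Prolong $[x_j,w]$ to twice its length, ending at $q$. For $y\in B(w,7cr_j)$, we have $\angle x_jyq\ge\pi-1/10$ by \eqref{eq:round} and Lemma \ref{lem:local}(2).

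Move $y\in U$ towards $x_j$ if $h_j(y)\ge0$, and towards $q$ if $h_j(y)\le0$, until it first reaches $G_j$. The motion stays in $B_j$. By Lemma \ref{lem:slope}, it ends within time $3|h_j(y)|\le6cr_j$. Let $\Pi(y)$ be the endpoint.

Suppose that $y,y'$ are on the same side of $G_j$, with stopping times $t\le t'$. At time $t$ the two points are at distance at most $|y,y'|$. Hence $t'-t\le6|y,y'|$, and $|\Pi(y),\Pi(y')|\le7|y,y'|$. For points on opposite sides, pass through a point of $[y,y']\cap G_j$.

(2) Say $\Delta:=|x_j,w'|-|x_j,w|\ge0$; the other case is symmetric. Take $w''\in[x_j,w']$ with $|x_j,w''|=|x_j,w|$. Then $h_j(w'')\le-\Delta/3$, so $|w,w''|\ge\Delta/6$. Comparison and the law of cosines give $|w,w''|^2\le2(|w,w'|^2-\Delta^2)$. Thus $\Delta^2\le\frac{72}{73}|w,w'|^2$. Since $|w,w'|\le2c|x_j,w|$, the law of cosines gives the conclusion.
\end{proof}

From now on, we assume also $\eta\le c_1/100$.

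By Lemma \ref{lem:frontier}(1), $G_j$ is locally contractible. By \eqref{eq:generic}, it has dimension at most one, so every Jordan curve in it is a retract of it. Hence each point of $G_j$ has a neighborhood in $G_j$ containing no Jordan curve. So $G_j$ is compact and is locally a dendrite, where we allow isolated points.

Put $G:=\bigcup_jG_j$, and let $T$ be the set of points lying in at least three cells. The set $T$ is locally finite by \eqref{eq:generic}. The set $G\cap\Gamma$ is locally finite by Lemma \ref{lem:local}(1) and \eqref{eq:star}. Near a point of $G\setminus T$, we have $G=G_j=G_k$ for a unique pair $j,k$. Hence the closure of each component of $G\setminus T$ lies in one set $G_j\cap G_k$, and $G$ is also locally a dendrite.

A compact local dendrite contains only finitely many Jordan curves \cite[\S51]{Ku}. So there is a locally finite graph $K\subset G$, with $T\cup(G\cap\Gamma)$ among its vertices, such that the closure of each component of $G\setminus K$ is a dendrite meeting $K$ in exactly one point. Collapsing these dendrites gives a retraction $\varrho:G\to K$. It does not increase lengths of curves, and it maps $G_j$ onto the finite subgraph $K_j:=K\cap G_j$.

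Subdivide $K$ so that it is simplicial and each edge $ww'$ of each $K_j$ satisfies
\begin{equation}\label{eq:edge}
\mathrm{length}(ww')\le7|w,w'|\le cr_j .
\end{equation}
This is possible because a sufficiently short arc of $G_j$ from $w$ to $w'$ is contained in $\Pi([w,w'])$.

\subsection{The complex and the link condition}

Let $\tilde K$ be the graph $K$ in which each edge $ww'$ is given the length $|w,w'|$. For each $j$, let $P_j$ be the cone over $\tilde K_j$ with apex $\tilde x_j$. Give the edge $\tilde x_jw$ the length $|x_j,w|$, and the triangle $\tilde x_jww'$ the metric of the comparison triangle. These triangles are nondegenerate by Lemma \ref{lem:frontier}(2). Let $P$ be the union of the cones $P_j$, glued along $\tilde K$. It is a connected locally finite $M^2_\kappa$-complex, and it is finite if $Y$ is compact.

We use two maps from $P$ to $Y$.
\begin{itemize}
\item Reshetnyak's majorization theorem, applied to each triangle, gives a $1$-Lipschitz map $f:P\to Y$ that sends edges to the corresponding geodesics, with $f(P_j)\subset B_j$. This map is proper, so $P$ is a proper space.
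\item The map $f_0:P\to Y$ sends each edge of $\tilde K$ to the corresponding arc of $K$ with constant speed. For $b\in\tilde K_j$, it sends $[\tilde x_j,b]$ to $[x_j,f_0(b)]$ with constant speed. By \eqref{eq:star}, $f_0(P_j)\subset C_j$ and $f_0^{-1}(G)=\tilde K$.
\end{itemize}
Write a point of a triangle of $P_j$ as $(\lambda,b)$, where $\lambda\in[0,1]$ is the radial fraction and $b$ is arclength on the base. By \eqref{eq:round} and Lemma \ref{lem:frontier}(2), the metric is uniformly comparable to $r_j^2d\lambda^2+\lambda^2db^2$. Together with \eqref{eq:edge}, this shows that $f_0$ is $O(1)$-Lipschitz.

\begin{prop}\label{prop:link}
$P$ and all the cones $P_j$ are locally $\CAT(\kappa)$.
\end{prop}
\begin{proof}
By the link condition \cite[II.5.6]{BH}, it suffices to show that every simple loop in the link of a vertex of $P$ has length at least $2\pi$. Such a loop determines a closed geodesic polygon in $Y$, and its length is the sum of comparison angles in Lemma \ref{lem:polygon}. So we must show that this polygon is not null-homotopic in a punctured small ball around the image of the vertex.

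\medskip\noindent
\emph{Case 1. The vertex is $\tilde x_j$.} The loop is a Jordan curve $J\subset K_j$. By \eqref{eq:round} and \eqref{eq:edge}, the polygon is homotopic to $J$ in $B\setminus\{x_j\}$, where $B=B(x_j,2r_j)$. We show that $x_j\in\inte J$.

The curve $J$ contracts in the geodesic cone from $x_j$ over $J$, so this cone contains $\inte J$. By \eqref{eq:star}, $h_j<0$ on $\inte J$. By Theorem \ref{thm:LS}(1), the minimum of $h_j$ on $J\cup\inte J$ is attained at some $y\in\inte J$.

Suppose $y\ne x_j$, and prolong $[x_j,y]$ slightly to a point $q$. By Theorem \ref{thm:LS}(2), $[q,y]$ can be prolonged beyond $y$ inside $\inte J$. By Lemma \ref{lem:local}(3), this prolongation makes an angle at most $\eta$ with $\up_y^{x_j}$. So $h_j$ decreases along it by Lemma \ref{lem:slope}, a contradiction.

\medskip\noindent
\emph{Case 2. The vertex is a vertex $w$ of $K$.} The loop has the form
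\[
w_1,\ \tilde x_{j_1},\ w_2,\ \tilde x_{j_2},\ \ldots,\ w_m,\ \tilde x_{j_m}\qquad(m\ge2).
\]
Here the $w_i$ are distinct, the $j_i$ are distinct, and the edges $ww_i$ and $ww_{i+1}$ lie in $K_{j_i}$. Let $D\subset P$ be the disk formed by the corresponding $2m$ triangles. Its image under $f_0$ lies in a small ball $B$ around $w$. The curve $f_0(\pa D)$ is our polygon, and only the center of $D$ is mapped to $w$.

Put $j:=j_1$. Take an open ball $N\subset B$ around $w$ such that $N\cap G_j$ contains no Jordan curve, and set $N^*:=N\setminus\{w\}$. The polygon is homotopic in $B\setminus\{w\}$ to the image $\sigma\subset N^*$ of a small circle around the center of $D$. The inclusion $N^*\subset B\setminus\{w\}$ is a homotopy equivalence. So it suffices to show that $\sigma$ is not null-homotopic in $N^*$.

The initial parts of the arcs $ww_1$ and $ww_2$ lie in different components of $G_j\cap N^*$. Let $\psi$ be $1$ on the first of these components and $0$ on the rest of $G_j\cap N^*$. Extend $\psi$ continuously to $C_j\cap N^*$ by Tietze's theorem, and put $\psi=0$ outside $C_j$. Then $\psi$ defines a continuous map $N^*\to\mathbb R/\mathbb Z$.

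The loop $\sigma$ consists of one path in $C_j$ from $ww_1$ to $ww_2$, followed by paths in other cells. On the other cells, $\psi$ vanishes modulo $\mathbb Z$. So $\psi\circ\sigma$ has degree $\pm1$. This completes the proof.
\end{proof}

Radial contraction of $P_j$ does not increase lengths, and $P_j$ lies within distance $r_j$ of its apex. So $P_j$, with its own length metric, is $\CAT(\kappa)$ by Lemma \ref{lem:radius}.

\subsection{Lipschitz homotopy approximation}

\begin{lem}\label{lem:g0}
There is a map $g_0:Y\to P$ that sends each $C_j$ into $P_j$, is $\Lambda(x_j)$-Lipschitz as a map $C_j\to P_j$, and satisfies $g_0\circ f_0=1$ on $\tilde K$.
\end{lem}
\begin{proof}
Put $g_0:=f_0^{-1}\circ\varrho$ on $G$. This map does not increase lengths. If $w,w'\in G_j$ and $|w,w'|\le cr_j$, then $\Pi([w,w'])$ joins them in $G_j$ and has length at most $7|w,w'|$. For the other pairs, use that $P_j$ has diameter at most $2r_j$. Thus $g_0:G_j\to P_j$ is $O(1)$-Lipschitz. Extend it to $C_j$ by Theorem \ref{thm:ext}.
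\end{proof}

\begin{lem}\label{lem:uniform}
There is a scale $R$, independent of $\Gamma$ and $s$, such that if $s\le R$, then $B(z,R(f(z)))$ is small for every $z\in P$.
\end{lem}
\begin{proof}
Join the identity of each $P_j$ to $g_0\circ f_0$ by the geodesic homotopy. These homotopies are constant on $\tilde K$, so they fit together to a homotopy of $P$. Each stage is $\Lambda$-Lipschitz on $P_j$, and the tracks in $P_j$ have length at most $2r_j$.

Let $\gamma$ be a loop at $z$ of length less than $5R$, where $R=R(f(z))$ is still to be chosen. First deform $\gamma$ to $g_0f_0\gamma$ by this homotopy. The loop $f_0\gamma$ has length $O(R)$. If $R$ is small compared with $s_0$, it contracts radially to its base point in $Y$ without increasing its length. Apply $g_0$ to this contraction.

Conjugating by the track of $z$, we obtain a contraction of $\gamma$ through loops at $z$ of length at most $\Lambda R$. Choose the scale $R\le1/20$ so that this is less than $\pi/2$, and apply Lemma \ref{lem:radius}.
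\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $\delta$ be given by Theorem \ref{thm:upgrade} for $Y$, $\e$ and the scale $R/2$. Choose $s\le R$ so small that $\Lambda s$, at all points of $B(y,2)$, is much smaller than $\delta(y)$. Take a locally finite $s$-dense set $F\subset Y$. Enlarge $\Gamma$ by a minimal geodesic between every two points of $F$ at distance at most $2$. Then carry out the construction above, and put $\varphi:=g_0$.

Every $y\in C_j$ satisfies $fg_0(y)\in B_j$, so $|fg_0(y),y|\le2r_j$. For $z\in P_j$, we have $f(z)\in B_j$ and $g_0(x_j)\in P_j$, so $|g_0f(z),z|\le(\Lambda+2)r_j$. This proves condition (3) of Theorem \ref{thm:upgrade}. Condition (1) follows from Lemma \ref{lem:uniform}.

By Lemma \ref{lem:local}(1), each $e\in F$ is one of the centers $x_j$. Let $\tilde e$ be the corresponding apex. Consider the segment of $\Gamma$ between $e,e'\in F$. By Lemma \ref{lem:local}(1) and \eqref{eq:star}, it meets each cell either not at all, or in one or two radial segments from the center to $G\cap\Gamma$. So it is the image of an edge path in $P$ of the same length, and $|\tilde e,\tilde e'|\le|e,e'|$.

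Now let $|y,y'|\le1$, and take nearest points $e,e'\in F$. Since $|g_0(y),\tilde e|\le\Lambda s$, and likewise for $y'$, we get
\[
|g_0(y),g_0(y')|\le|y,y'|+\delta(y).
\]
This is condition (2). Hence $f$ is an $\e$-equivalence. The assertion on geodesic completeness is the next lemma.
\end{proof}

\subsection{Geodesic completeness}

\begin{lem}
If $Y$ is geodesically complete, then so is $P$.
\end{lem}
\begin{proof}
Let $w$ be a non-isolated point of $G_j$. We first show that $w$ is not an endpoint of $G_j$. Put $\xi:=\up_w^{x_j}$ and
\[
\Omega:=\{v\in\Sigma_w\,|\,c_1/2\le\angle(\xi,v)\le\pi-c_1/2\}.
\]
For $v\in\Omega$, let $\tau(v)$ be the point of $[\xi,v]$ at distance $c_1/4$ from $\xi$. By \eqref{eq:tripod}, $\tau$ is locally constant on $\Omega$. For $w'\in G_j\setminus\{w\}$ near $w$, Lemmas \ref{lem:frontier}(2) and \ref{lem:local}(2) give
\begin{equation}\label{eq:band}
c_1-\eta\le\angle(\xi,\up_w^{w'})\le\pi-c_1 .
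\end{equation}
So it suffices to show that $w'\mapsto\tau(\up_w^{w'})$ is nonconstant on every punctured neighborhood of $w$ in $G_j$.

Fix such a point $w'$, and prolong $[w',w]$ by a small length $t$, to a point $w''$. Put $v:=\up_w^{w'}$ and $v':=\up_w^{w''}$. By Lemma \ref{lem:local}(3),
\[
\pi\le\angle(\xi,v)+\angle(\xi,v')\le\pi+\eta .
\]
Hence $c_1\le\angle(\xi,v')\le\pi-c_1+2\eta$. Also $\tau(v)\ne\tau(v')$, since otherwise $\angle(v,v')\le\pi+\eta-c_1/2<\pi$.

Let $q$ be as in the proof of Lemma \ref{lem:frontier}. The point $w^*:=\Pi(w'')\in G_j$ lies on $[x_j,w'']\cup[w'',q]$ and tends to $w$ as $t\to0$. The angles $\ta x_jww''$ and $\ta w''wq$ tend to $\angle(\xi,v')$ and $\angle(v',\up_w^q)$. By Lemma \ref{lem:local}(3), these limits have sum at most $\pi+\eta$, and both are less than $\pi$. So for small $t$, the two geodesics miss $w$, and $v^*:=\up_w^{w^*}$ is defined. Apply \eqref{eq:alex} to the geodesic containing $w^*$. Using $\angle(\xi,\up_w^q)=\pi$, we get in either case
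\[
\angle(v^*,v')\le|\angle(\xi,v^*)-\angle(\xi,v')|+2\eta .
\]
By \eqref{eq:band} for $w^*$ and \eqref{eq:tripod}, $\tau(v^*)=\tau(v')\ne\tau(v)$. Thus $G_j$ has no endpoints.

It follows that $G=K$, and that no $K_j$ has a vertex of degree one. Each $K_j$ has at least two vertices, since some geodesic passes through $x_j$. Each edge of $K$ lies in two cells, and each vertex in at least two. So every edge of $P$ lies in no triangle or in at least two, and no vertex link is a single point. By Proposition \ref{prop:link}, every direction in $P$ then has an opposite one, and geodesics can be prolonged.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
If $X$ is geodesically complete, then it is tame with $\Gamma=\emptyset$, and Theorem \ref{thm:tame} applies directly. In general, assume $\e\le1$. Theorems \ref{thm:core} and \ref{thm:tame} give $\e/4$-equivalences $P\to Y\to X$. Composing the maps and concatenating the homotopies shows that $P\to X$ is an $\e$-equivalence. If $X$ is compact, then so is $Y$, and $P$ is finite.
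\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LS}]
Give each of the finitely many components its length metric, which does not change the topology or the local geometry. Then apply Theorem \ref{thm:main} with $\kappa=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024.

\bibitem{BKS} M.~Bestvina, B.~Kleiner and M.~Sageev, \emph{Quasiflats in $\CAT(0)$ $2$-complexes}, Algebr. Geom. Topol. 16 (2016).

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BB} Yu.~Burago and S.~Buyalo, \emph{Metrics of curvature bounded above on $2$-polyhedra II}, St. Petersburg Math. J. 10 (1999).

\bibitem{DGPS} S.~Di Marino, N.~Gigli, E.~Pasqualetto and E.~Soultanis, \emph{Infinitesimal Hilbertianity of locally $\CAT(\kappa)$-spaces}, arXiv:1812.02086.

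\bibitem{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{GK} G.~Godefroy and N.~Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003).

\bibitem{Kl} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

\bibitem{Ku} K.~Kuratowski, \emph{Topology II}, Academic Press, 1968.

\bibitem{LSc} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem{LeN} J.~Lee and A.~Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005).

\bibitem{LN} A.~Lytchak and K.~Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019).

\bibitem{LS} A.~Lytchak and S.~Stadler, \emph{Curvature bounds of subsets in dimension two}, arXiv:2105.00726. Numbers refer to the arXiv version.

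\bibitem{NSY1} K.~Nagano, T.~Shioya and T.~Yamaguchi, \emph{Two-dimensional metric spaces with curvature bounded above I}, arXiv:2102.00623.

\bibitem{NSY2} K.~Nagano, T.~Shioya and T.~Yamaguchi, \emph{Two-dimensional metric spaces with curvature bounded above II}, arXiv:2308.16398.

\bibitem{OP} D.~Osajda and P.~Przytycki, \emph{Tits alternative for $2$-dimensional $\CAT(0)$ complexes}, arXiv:2110.01845.

\bibitem{Ri} R.~Ricks, \emph{Closed subsets of a $\CAT(0)$ $2$-complex are intrinsically $\CAT(0)$}, Algebr. Geom. Topol. 21 (2021).

\bibitem{St} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\end{thebibliography}

\end{document}
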